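\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amssymb, amsthm, fullpage}

\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\rM}{\mathrm{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\oK}{\overline{K}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mainth}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\theoremstyle{remark}
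\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Galois orbits of periodic points]{Galois orbits of periodic points in algebraic families of rational functions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\subjclass[2020]{Primary 37P45; Secondary 37F46, 37P30}
\keywords{dynatomic polynomial, dynatomic curve, monodromy, multiplier,
parabolic bifurcation, critical height, non-archimedean potential theory}

\begin{abstract}
For a family of rational functions of degree $d>1$ defined by critical orbit
relations and non-repelling multipliers, we show that the number of irreducible
factors of the $n$-th dynatomic polynomial is bounded independently of $n$.
For large $n$, apart from boundedly many cycles, every point of period $n$ has
at least $d^n/C(d)$ Galois conjugates. For any non-isotrivial one-parameter
family that is not a flexible Latt\`es family, we show the same bounds for the
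connected components of the curve of period $n$ points.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

When a dynamical system travels along a loop in a parameter space, its periodic
points are permuted. For an algebraic family of rational functions on $\bP^1$,
the resulting group of permutations of the points of period $n$ is the Galois
group of the $n$-th dynatomic polynomial. Its orbits correspond to the
irreducible components of the variety of those points. A basic question about
these groups and varieties (see \cite[\S6, \S9, \S10]{Trends} for a survey) is
how far the action is from being transitive as $n\to\infty$.

The model for this question is the theory of torsion points. For a
non-isotrivial family of complex elliptic curves, the monodromy group has bounded
index in $\mathrm{SL}_2(\bZ/N\bZ)$, so the points of exact order $N$ form a
bounded number of irreducible curves (Igusa \cite{Igusa}). All the levels $N$ are
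governed by a single local system. Periodic points have no such structure. The
variety of period $n$ points is ramified over parabolic parameters, whose number
grows exponentially with $n$, and no tower relates the different periods.

For the unicritical polynomial family
\begin{gather*}
 z\mapsto z^d+t,\quad t\in\bC,
\end{gather*}
the answer is classical. Every dynatomic polynomial is irreducible and has the
largest possible Galois group, by Bousch \cite{Bousch}, Lau--Schleicher
\cite{LS}, and Morton \cite{Morton96,Morton98} (see also \cite{BT,GO}). Morton's
criterion applies to some other polynomial families, and generic endomorphisms
were treated by Fakhruddin \cite{Fakhruddin}. For the curve of quadratic rational
functions having a critical point of period $2$, the groups for $n=3,4$ were
computed by Krumm--Lacy \cite{KL}, and Manes \cite{Manes} showed that symmetries
can cause reducibility. Much less is known about a general family. Ji and Xie
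\cite{JX} recently proved that the gonality, and hence the degree, of distinct
dynatomic curves tends to infinity in every non-isotrivial one-parameter family,
extending Doyle--Poonen \cite{DP}. This bounds the number of components in period
$n$ by $o(d^n)$, and we know of no better bound in that generality.

Our aim is to establish a dynamical counterpart of Igusa's bound. We bound the
number of irreducible components independently of $n$ for the families defined
by critical orbit relations and by non-repelling multipliers other than roots of
unity, in every degree and dimension. We also bound the number of connected
components for every non-isotrivial one-parameter family other than the flexible
Latt\`es ones. Both bounds follow from an isoperimetric inequality: a set of
periodic points which is not a definite proportion of all of them must collide
often with its complement.

\subsection*{Organization of the paper}
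In Section \ref{sec:mainth}, we define the families to be studied and state the
main results (Theorems \ref{th:galois}, \ref{th:connected}, and \ref{th:iso}).
Section \ref{sec:background} collects the facts we use from potential theory,
heights, and complex dynamics. We show Theorems \ref{th:iso} and
\ref{th:connected} in Section \ref{sec:iso}, and Theorem \ref{th:galois} in
Section \ref{sec:galois}. Section \ref{sec:examples} contains three examples
which delimit the statements.

\section{Main results}\label{sec:mainth}

\subsection{Families and their periodic points}
Fix an integer $d>1$. Let $\Rat_d$ be the space of rational functions of degree
$d$ on $\bP^1$, and let $\rM_d$ be its quotient by conjugation. A \emph{family}
is a morphism $t\mapsto f_t$ from a smooth irreducible complex quasi-projective
variety $V$ to $\Rat_d$. We identify it with a rational function $f$ over
$K:=\bC(V)$. It is \emph{isotrivial} if the induced map $V\to\rM_d$ is constant,
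and is a \emph{Latt\`es family} if every $f_t$ is a flexible Latt\`es map.

\begin{notation}
For $n\in\bN$, let $P_n\subset\bP^1(\oK)$ be the set of points of exact period
$n$ under $f$, and let $\lambda_a:=(f^n)'(a)\in\oK$ be the multiplier of
$a\in P_n$. We have $\#P_n\le d^n$ for $n>1$.
\end{notation}

As an abstract field $\oK$ is isomorphic to $\bC$, so only finitely many cycles
of $f$ have a multiplier which is $0$ or a root of unity. Hence for large $n$,
the $n$-th dynatomic polynomial $\Phi_n$ of $f$ (\cite[\S4.1]{Silverman}) has
simple roots, and these are the points of $P_n$. The irreducible factors of
$\Phi_n$ over $K$ then correspond to the orbits of $\Gal(\oK/K)$ in $P_n$.

\subsection{Dynamical slices}
Let $\delta(f)$ be the number of grand orbits in $\bP^1(\oK)$ which contain a
non-preperiodic critical point of $f$. Let $\kappa(f)$ be the number of cycles
in $\bP^1(\oK)$ whose multiplier is a constant $\rho\in\bC$ such that
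$0<|\rho|\le1$ and $\rho$ is not a root of unity.

\begin{definition}
A family $f$ over $V$ is a \emph{dynamical slice} if $\dim V\ge1$, the map
$V\to\rM_d$ is generically finite onto its image, $f$ is not a Latt\`es family,
and
\begin{gather*}
 \delta(f)-\kappa(f)\le\dim V.
\end{gather*}
\end{definition}

For the generic rational function, $\delta-\kappa=2d-2=\dim\rM_d$. Making a free
critical point preperiodic, merging two free critical orbits, or prescribing one
more multiplier $\rho$ as above lowers $\delta-\kappa$ by at least one. So the
definition says that such conditions account for the codimension of the family.
Examples are the families of all rational functions and of all polynomials of
degree $d$, and the unicritical family. Further examples, for every $m$ and for
$\rho$ equal to $0$ or as above, are the components of Milnor's curves
$\mathrm{Per}_m(\rho)$ of quadratic rational functions \cite{Milnor93}, and their
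analogues for cubic polynomials. (We pass to a finite cover of an open subset
when this is needed to get a family.)

\subsection{Collision numbers}\label{sec:collision}
Suppose that $\dim V=1$. Let $B$ be the smooth compactification of $V$, and set
$S:=B\setminus V$. Each $v\in B$ gives the absolute value
$|\cdot|_v=e^{-\mathrm{ord}_v}$ on $K$. For a finite extension $K'$ of $K$ and a
place $w$ of $K'$ over $v$ with ramification index $e_w$, let $|\cdot|_w$ be the
corresponding extension of $|\cdot|_v$. For a function $w\mapsto\varphi_w$ and a
subset $U\subset B$, we write
\begin{gather*}
 \int_U\varphi:=\sum_{v\in U}\sum_{w\mid v}\frac{e_w}{[K':K]}\,\varphi_w .
\end{gather*}
The weights over each $v$ add up to $1$. We always take $K'$ so large that all
the points involved are defined over it, and the sums do not depend on this
choice. Let $[\cdot,\cdot]_w\le1$ be the chordal metric at $w$. Two points
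$a,b$ \emph{collide} at $w$ if $[a,b]_w<1$. The \emph{collision number} of two
disjoint finite subsets $A,A'\subset\bP^1(\oK)$ is
\begin{gather*}
 A\cdot A':=\int_V\,\sum_{a\in A}\sum_{b\in A'}\bigl(-\log[a,b]\bigr)\ \ge0 .
\end{gather*}
If $A$ and $A'$ are Galois stable, this is the intersection number of their
closures in $V\times\bP^1$.

Let $\hat h$ be the canonical height of $f$ on $\bP^1(\oK)$. The \emph{critical
height} of $f$ is $h:=\sum_c\hat h(c)$. Here and below, $c$ ranges over the
$2d-2$ critical points of $f$, counted with multiplicity.

\subsection{Main results}
Our principal result is the following.

\begin{mainth}\label{th:galois}
For every $d>1$, there is a constant $C(d)$ with the following property. Let $f$
be a dynamical slice of degree $d$. Then there is a constant $C_f$ such that for
every large enough $n$, there is a union $E_n\subset P_n$ of at most $C_f$ cycles
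for which
\begin{enumerate}
\item[(i)] $E_n$ meets at most $C_f$ Galois orbits,
\item[(ii)] $[K(a):K]\ge d^n/C(d)$ for every $a\in P_n\setminus E_n$, and
\item[(iii)] the cycles in $P_n\setminus E_n$ are partitioned into at most $C(d)$
classes $O_i$ such that the image of $\Gal(\oK/K)$ in the permutation group of
the cycles in $P_n$ contains $\prod_i\Sym(O_i)$.
\end{enumerate}
In particular, the number of irreducible factors of $\Phi_n$ over $K$ is bounded
independently of $n$.
\end{mainth}

Irreducibility itself fails for some slices (Subsection \ref{sec:reducible}). For
polynomial slices with $\delta(f)\le\dim V$, we can take $E_n=\emptyset$
(Remark \ref{th:polynomial}). We have not proved this for all slices.

For a general one-parameter family, we obtain the same bounds for connected
components. We do not obtain them for irreducible components, and in that
generality the assertion (ii) is false (Subsection \ref{sec:symmetric}).

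\begin{mainth}\label{th:connected}
Let $f$ be a family of degree $d$ over a curve $V$ which is neither isotrivial
nor a Latt\`es family, and let $X_n$ be the closure of $P_n$ in $V\times\bP^1$.
There is a constant $C_f$ such that for every large enough $n$, each connected
component of $X_n$ has degree at least $d^n/C(d)$ over $V$, except for at most
$C_f$ components of total degree at most $C_f\,n$. In particular, the number of
connected components of $X_n$ is bounded independently of $n$.
\end{mainth}

Both theorems rest on the next inequality, which has the same shape as the
edge-isoperimetric inequality for the discrete cube \cite{Harper}.

\begin{mainth}\label{th:iso}
For every $d>1$, there is a constant $C_1(d)$ with the following property. Let
$f$ be as in Theorem \ref{th:connected}. Then $h>0$, and there is a constant
$C_f$ such that for every large enough $n$ and every subset $A\subset P_n$ with
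$\#A\ge C_f\,n$,
\begin{gather*}
 A\cdot(P_n\setminus A)\ \ge\ \frac h3\cdot\#A\cdot
 \Bigl(\log_d\frac{d^n}{\#A}-C_1(d)\Bigr).
\end{gather*}
\end{mainth}

The proof compares two counts. The collisions of a point $a\in P_n$ with the
other fixed points of $f^n$ are the zeros of $\lambda_a-1$, and there are about
$nh$ of them. On the other hand, a point in a set of $D$ periodic points collides
with the others in that set at most about $h\log_dD$ times on average. It is
essential that the same constant $h$ occurs in both counts.

\section{Background}\label{sec:background}

\subsection{Non-archimedean potential theory}\label{sec:potential}
We refer to \cite[\S8.10, \S10]{BR10} and \cite[\S2]{GOV}. Let $k$ be an
algebraically closed field which is complete for a non-trivial non-archimedean
absolute value of residue characteristic $0$, and let $f\in\Rat_d(k)$. Choose a
homogeneous lift $F$ of $f$ whose largest coefficient has absolute value $1$, and
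set $r:=-\log|\Res F|\ge0$. So $r=0$ means good reduction. With the maximum norm
on $k^2$, the function $\tau(x):=\log\|F(X)\|-d\log\|X\|$, where $X$ is a lift of
$x\in\bP^1(k)$, takes its values in $[-r,0]$, and
\begin{gather}
 [f(x),f(y)]\le e^{2r}[x,y]\label{eq:lipschitz}
\end{gather}
(\cite[Theorem 2.14]{Silverman}). The normalized dynamical Green function and the
Arakelov--Green kernel of $f$ are
\begin{gather*}
 g:=\sum_{j\ge0}\frac{\tau\circ f^j}{d^{j+1}}+\frac{r}{2d(d-1)}
 \quad\text{and}\quad G(x,y):=-\log[x,y]+g(x)+g(y).
\end{gather*}
We have $|g|\le r$, so $G\ge-2r$. Since $\tau(x)=\tau(y)$ when $[x,y]<e^{-r}$,
the function $g$ is H\"older continuous by \eqref{eq:lipschitz}. Its exponent
$\alpha>0$ and its constant depend only on $d$ and $r$. Counting preimages with
multiplicity, we have
\begin{gather}
 G(f(x),y)=\sum_{y'\in f^{-1}(y)}G(x,y')\label{eq:pullback}
\end{gather}
(\cite[\S10.2]{BR10}).

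Let $f^\#(x)=|\det DF(X)|\,\|X\|^2/\|F(X)\|^2$ be the chordal derivative, and for
$j\ge0$ set
\begin{gather*}
 \ell_j(x):=\lim_{x'\to x}\bigl(G(x,x')-G(f^j(x),f^j(x'))\bigr)
 =\log(f^j)^\#(x)+2g(x)-2g(f^j(x)).
\end{gather*}
If $f^j(x)=x$, then $\ell_j(x)=\log|(f^j)'(x)|$. Factor $\det DF$ into linear
forms, and note that $g\circ f-d\cdot g+\tau$ is constant. This gives a constant
$L$, which is $0$ if $r=0$, such that
\begin{gather}
 \ell_j(x)=jL-\sum_{i=0}^{j-1}\sum_cG(f^i(x),c).\label{eq:derivative}
\end{gather}
(The constant $L$ is the Lyapunov exponent of $f$; cf.\ DeMarco \cite{DeMarco03}.)

We use the following two formulas from Okuyama \cite[\S3.1 and Remark
4.2]{Okuyama}, where they serve to factor the discriminants of dynatomic
polynomials, as Morton--Vivaldi \cite{MV} did for polynomials. Let $b$ range over
the fixed points of $f^n$, counted with multiplicity, and let $a$ be a simple
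one. Then
\begin{gather}
 G(f^n(x),x)=\sum_bG(x,b)\quad\text{and}\quad
 -\log|(f^n)'(a)-1|=\sum_{b\ne a}G(a,b).\label{eq:multiplier}
\end{gather}

Finally we recall the regularization of Favre and Rivera-Letelier
\cite[\S4]{FR06}. For $T>0$, set
\begin{gather*}
 G^T(x,y):=\min\{-\log[x,y],T\}+g(x)+g(y).
\end{gather*}
Let $x_T$ be the Berkovich point given by the closed chordal disk of radius
$e^{-T}$ around $x$. The kernel $G$ extends to the Berkovich line. The potential
of the equilibrium measure $\mu_f$ for this kernel vanishes identically, and a
signed measure of total mass $0$ with continuous potential has non-negative
energy. Applying this to $\sum_is_i(\delta_{(x_i)_T}-\mu_f)$ for real $s_i$, we
see that
\begin{gather}
 (x,y)\mapsto G(x_T,y_T)=G^T(x,y)+O(e^{-\alpha T})
 \quad\text{is positive semidefinite.}\label{eq:positive}
\end{gather}
The error term comes from the H\"older continuity of $g$.

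\subsection{Heights}\label{sec:heights}
Let $f$ be as in Theorem \ref{th:connected}, and add the suffix $w$ to the
objects above at the place $w$. Over $V$ we have $r_w=L_w=0$ and
$G_w=-\log[\cdot,\cdot]_w\ge0$. Set $H:=\int_Sr$. By the product formula, $H$ is
$2d$ times the height of the coefficient vector of $f$, and
\begin{gather}
 \int_BG(x,y)=\hat h(x)+\hat h(y)\quad\text{for distinct }x,y\in\bP^1(\oK).
 \label{eq:product}
\end{gather}
Summing \eqref{eq:derivative} over all places, at a periodic point with non-zero
multiplier, we get
\begin{gather}
 \int_SL=h.\label{eq:lyapunov}
\end{gather}
By Thurston's rigidity theorem \cite{DH93}, some critical point of $f$ is not
preperiodic. By Baker \cite{Baker09}, a non-preperiodic point of a non-isotrivial
$f$ has positive canonical height. Hence $h>0$.

The next lemma is a function field form of Ingram's theorem. It is needed only to
make $C(d)$ and $C_1(d)$ independent of $f$.

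\begin{lemma}\label{th:ingram}
There is a constant $C_0(d)$ such that, after a finite extension of $K$ and a
conjugation of $f$, we have $H\le C_0(d)\,h$.
\end{lemma}

\begin{proof}
Fix an affine embedding $\rM_d\subset\mathbb{A}^N\subset\bP^N$ over $\bQ$, and
let $\deg[f]$ be the degree of the induced map $B\to\bP^N$. Ingram \cite{Ingram}
(see also \cite{GOV}) proved that there is $c_0=c_0(d)>0$ such that, on
$\rM_d(\overline\bQ)$ outside the flexible Latt\`es locus, the critical height is
at least $c_0$ times the Weil height, minus a constant.

We may assume that the critical points of $f$ are defined over $K$. Suppose first
that $B$ and $f$ are defined over $\overline\bQ$. Apply Ingram's inequality to
$f_t$, divide by a degree one height of $t$, and let that height tend to
infinity. By the specialization theorem of Call--Silverman
\cite[Theorem 4.1]{CS}, the limit is $h\ge c_0\deg[f]$. In general, $B$, $f$, and
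the critical points are defined over a finitely generated $\overline\bQ$-algebra.
A general specialization to $\overline\bQ$ preserves $\deg[f]$, is not a Latt\`es
family, and does not increase the degree of any $f^j(c):B\to\bP^1$. So again
$h\ge c_0\deg[f]$.

Each irreducible subvariety $Y\subset\rM_d$ is dominated by a subvariety of
$\Rat_d$ which is generically finite over $Y$. Over a dense open subset of $Y$,
this subvariety is surjective and its affine coordinates satisfy monic equations
with regular coefficients. So every $\oK$-point of that open subset lifts to a
point of $\Rat_d$ whose height is larger by at most a constant factor. There is
no additive constant, since all these data are defined over $\bC$. Noetherian
induction on $\rM_d$ gives a conjugate of $f$ whose height is at most a constant,
depending only on $d$, times $\deg[f]$.
\end{proof}

\subsection{Non-repelling cycles and quadratic differentials}\label{sec:epstein}
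Let $\phi\in\Rat_d(\bC)$, and let $x$ be a point of exact period $m$ whose
multiplier is a primitive $q$-th root of unity. There is $\nu\ge1$ such that $x$
is a fixed point of $\phi^n$ of multiplicity $\nu q+1$ for every multiple $n$ of
$mq$ (\cite[\S10]{Milnor3rd}). Define $\delta(\phi)$ and $\kappa(\phi)$ as in
Section \ref{sec:mainth}. We use the following two results of Epstein
\cite[\S1, \S2]{Epstein}.

\begin{enumerate}
\item[(E1)] We have $\kappa(\phi)+\sum\nu\le\delta(\phi)$, where the sum is over
the parabolic cycles of $\phi$. In particular, $\phi$ has at most $2d-2$
non-repelling cycles (the Fatou--Shishikura inequality).
\item[(E2)] Suppose that $\phi$ is not a Latt\`es map. Consider the meromorphic
quadratic differentials on $\bP^1$ whose poles are simple, except that along each
cycle counted by $\kappa(\phi)$ they may have the form
$(\beta\zeta^{-2}+O(\zeta^{-1}))d\zeta^2$, with $\beta$ constant on the cycle. The
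operator $\nabla:=\mathrm{Id}-\phi_*$ maps this space injectively into the space
of quadratic differentials with at most simple poles.
\end{enumerate}

\section{Proofs of Theorems \ref{th:iso} and \ref{th:connected}}\label{sec:iso}

Shrinking $V$ does not increase collision numbers. A finite extension of $K$
multiplies them and $h$ by the same factor, and a conjugation is an isometry at
all but finitely many places. So we may assume that the critical points of $f$
are defined over $K$ and that $H\le C_0(d)h$. The letter $C$ denotes positive
constants which may depend on $f$ and $V$, but not on $n$ or on the set $A$.

\subsection{Multipliers at the places in $S$}
The following is Fatou's classical argument for counting indifferent cycles.

\begin{lemma}\label{th:fatou}
For every large enough $n$, every $a\in P_n$, and every place $w$ over $S$, we
have $|\lambda_a-1|_w=|\lambda_a|_w\ge1$.
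\end{lemma}

\begin{proof}
Fix $v\in S$ and an extension $w$ of $v$ to $\oK$. Take $N$ distinct cycles whose
multipliers satisfy $|\lambda|_w<1$ or $|\lambda-1|_w<1$. In terms of a suitable
root $s$ of a local parameter at $v$, they give $N$ distinct cycles of a complex
rational function for small $s\ne0$. Their multipliers are holomorphic at $s=0$,
with the value $0$ or $1$ there. If $\lambda(0)=0$ or $\lambda\equiv1$, the cycle
is non-repelling for all small $s$. Otherwise $\lambda=1+\beta s^j+\cdots$ with
$\beta\neq0$, and the cycle is attracting for small $s$ along half of all the
directions. So along some direction at least $N/2$ of the cycles are
non-repelling, and $N\le4d-4$.

Hence such cycles have bounded periods. The bound does not depend on $w$, since
$S$ is finite and the extensions of $v$ are Galois conjugate. For larger periods,
$|\lambda|_w\ge1$ and $|\lambda-1|_w\ge1$, and the two are then equal.
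\end{proof}

From now on $n$ is large. Over $V$ we have $|\lambda_a|_w\le1$. So by Lemma
\ref{th:fatou} and the product formula, the height of $\lambda_a$ is
\begin{gather}
 \hgt(\lambda_a)=\int_S\log|\lambda_a|=-\int_V\log|\lambda_a-1|.\label{eq:height}
\end{gather}

\subsection{An energy estimate}
Let $A$ be a set of $D\ge1$ periodic points of $f$. Set
$T:=(2/\alpha)\log(2D)$, where $\alpha$ is a H\"older exponent valid at all places
over $S$. Set also
\begin{gather*}
 \cE_w(A):=\sum_{a\ne b}G_w(a,b)\quad\text{and}\quad
 W_w(A):=\sum_{a\ne b}\max\{0,-\log[a,b]_w-T\},
\end{gather*}
where the sums are over ordered pairs in $A$. By \eqref{eq:product},
\begin{gather}
 -\int_S\cE(A)=\int_V\cE(A)\ge0.\label{eq:energy}
\end{gather}

\begin{lemma}\label{th:discrepancy}
We have $\int_SW(A)\le CD\log(2D)$. Moreover, if for each $w$ over $S$ we choose a
point $y_w$ of $\bP^1$ over a valued extension of $(K',|\cdot|_w)$, then
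\begin{gather*}
 \int_S\Bigl|\sum_{a\in A}G^T(a,y)\Bigr|\le C\sqrt D\log(2D).
\end{gather*}
\end{lemma}

\begin{proof}
Set $Q_w:=\sum_{a,b\in A}G_w^T(a,b)$, the diagonal being included. Then
$Q_w+W_w(A)\le\cE_w(A)+D(T+2r_w)$, so \eqref{eq:energy} gives
$\int_S(Q+W(A))\le CD\log(2D)$. Since $D^2e^{-\alpha T}\le1$,
\eqref{eq:positive} gives $Q_w\ge-C$ and, by the Cauchy--Schwarz inequality,
\begin{gather*}
 \Bigl|\sum_{a\in A}G_w^T(a,y_w)\Bigr|\le(Q_w+C)^{1/2}(T+C)^{1/2}+C.
\end{gather*}
Both assertions follow, since the weights over $S$ add up to $\#S$.
\end{proof}

\subsection{Heights of multipliers}
Set $\Sigma_n:=\{a\in P_n:\hgt(\lambda_a)\le nh/2\}$.

\begin{proposition}\label{th:heights}
For every large enough $n$, the set $\Sigma_n$ has at most $Cn$ elements and
consists of at most $C$ Galois orbits. Moreover, at most $n^4$ points $a\in P_n$
satisfy $\hgt(\lambda_a)\le(n-1)h$.
\end{proposition}

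\begin{proof}
Let $A\subset P_n$ be non-empty, Galois stable, and $f$-invariant, and set
$D:=\#A\ge n$. Let $\sigma(A)$ be the maximum of $-\log[a,c]_w$ over $a\in A$,
the critical points $c$, and the places $w$ over $S$. From $|\lambda_a|_w\ge1$,
\eqref{eq:derivative}, and $G_w\ge-2r_w$, we get
\begin{gather}
 \sigma(A)\le Cn.\label{eq:sigma}
\end{gather}
We claim that
\begin{gather}
 \sum_{a\in A}\bigl(nh-\hgt(\lambda_a)\bigr)
 =n\sum_c\int_S\sum_{a\in A}G(a,c)
 \le Cn\bigl((D\log D)^{2/3}+\sigma(A)\bigr).\label{eq:defect}
\end{gather}
The equality follows from \eqref{eq:height}, \eqref{eq:derivative}, and
\eqref{eq:lyapunov}. For the inequality, fix $c$ and $w$. For $s>0$, let $N(s)$
be the number of $a\in A$ with $-\log[a,c]_w\ge T+s$. Then
\begin{gather*}
 \sum_{a\in A}G_w(a,c)=\sum_{a\in A}G_w^T(a,c)+\int_0^{\sigma(A)}N(s)\,ds.
\end{gather*}
As $A$ is Galois stable, $W:=W_w(A)$ depends only on the point of $S$ below $w$.
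So $W\le CD\log D$ by Lemma \ref{th:discrepancy}.

Suppose that $N(s)\ge1$. The ultrametric inequality gives
$N(s)(N(s)-1)s\le W$. For a second bound, fix one of these $N(s)$ points $a$. Let
$a'$ range over the others, and let $j$ range over the integers with
$0\le j<\min\{n,s/(4r_w+1)\}$. By \eqref{eq:sigma}, there are at least $s/C$ such
$j$. The pairs $(f^j(a),f^j(a'))$ are distinct, and each contributes at least
$s/2$ to $W$ by \eqref{eq:lipschitz}. Thus
\begin{gather*}
 N(s)-1\le\min\bigl\{(W/s)^{1/2},\,CW/s^2\bigr\}.
\end{gather*}
Splitting the integral at $s=W^{1/3}$, we get
$\int_0^{\sigma(A)}N(s)\,ds\le\sigma(A)+CW^{2/3}$. The sums of $G^T_w$ are bounded
by Lemma \ref{th:discrepancy}, and \eqref{eq:defect} follows.

If $A\subset\Sigma_n$, the left side of \eqref{eq:defect} is at least $Dnh/2$.
Since $D\ge n$ is large, this yields
\begin{gather}
 n\le D\le C\sigma(A).\label{eq:deep}
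\end{gather}
Taking $A=\Sigma_n$, we get $\#\Sigma_n\le Cn$ from \eqref{eq:sigma}. Next let $A$
be the set generated from one point of $\Sigma_n$ by $f$ and $\Gal(\oK/K)$. All
the points of $A$ have the same degree over $K$. By \eqref{eq:deep}, there are
$a\in A$, $c$, and $w$ with $-\log[a,c]_w\ge n/C$. By \eqref{eq:product} we have
$\int_B(-\log[a,c])\le h+2H$. Computed in $K(a)$, this is a sum of non-negative
terms with weights at least $1/[K(a):K]$. So $[K(a):K]\ge n/C$, and $\Sigma_n$
consists of at most $C$ orbits.

Finally, let $A$ be the set of all $a\in P_n$ with $\hgt(\lambda_a)\le(n-1)h$.
Then \eqref{eq:defect} gives $Dh\le Cn((D\log D)^{2/3}+n)$, so $D\le n^4$ for
large $n$.
\end{proof}

\subsection{Collisions within a set}
Baker \cite{Baker06} proved that $\cE_w(A)\ge-CD\log D$. We need a bound of this
kind with the sharp leading coefficient.

\begin{proposition}\label{th:discriminant}
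For every set $A$ of $D\ge1$ periodic points of $f$,
\begin{gather*}
 \int_V\cE(A)\le D\bigl(h\log_dD+(4d^2+16)H\bigr)+C\sqrt D\log^2(2D).
\end{gather*}
\end{proposition}

\begin{proof}
We compare $A$ with a union of generic fibers of iterates of $f$. Set
$J:=\lfloor\log_dD\rfloor$, and use the expansion of $D$ in base $d$ to write
\begin{gather*}
 D=d^{j_1}+\cdots+d^{j_m},\quad J\ge j_1\ge\cdots\ge j_m\ge0,
\end{gather*}
where each exponent occurs at most $d-1$ times. Let $\omega_1,\ldots,\omega_m$ be
indeterminates, let $\Omega$ be an algebraic closure of
$\bC(\omega_1,\ldots,\omega_m)$, and let $\Omega_i\subset\Omega$ be the algebraic
closure of $\bC(\omega_l:l\ne i)$. Denote by $\bL(\cdot)$ the field of Puiseux
series with the given field of coefficients.

Fix a place $w$ over $S$, and omit it from the notation. Embed $K'$ isometrically
in $\bL(\bC)\subset\bL(\Omega)$, and work in the completion of $\bL(\Omega)$.
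Since $\omega_i\notin\Omega_i$,
\begin{gather}
 [x,\omega_i]=1\quad\text{and}\quad|G(x,\omega_i)|\le2r
 \quad\text{for every }x\in\bP^1(\bL(\Omega_i)).\label{eq:generic}
\end{gather}
Set $R_i:=f^{-j_i}(\omega_i)$. The forward orbits of the critical points, of $A$,
and of $R_l$ for $l\ne i$ all lie in $\bP^1(\bL(\Omega_i))$. So $R_i$ consists of
$d^{j_i}$ simple preimages, and $R:=\bigcup_iR_i$ is a set of $D$ points disjoint
from $A$. For $y\in R_i$ write $\ell(y):=\ell_{j_i}(y)$, and set
$\Lambda:=\sum_{y\in R}\ell(y)$.

{\bfseries (i)} By \eqref{eq:derivative} and \eqref{eq:pullback}, with $j=j_i$,
\begin{gather*}
 \sum_{y\in R_i}\ell(y)=jd^jL-\sum_{l=0}^{j-1}d^l\sum_cG(f^{j-l}(c),\omega_i)
 \le jd^jL+4rd^j.
\end{gather*}
Hence
\begin{gather}
 \Lambda\le L\sum_ij_id^{j_i}+4rD.\label{eq:Lambda}
\end{gather}

{\bfseries (ii)} Let $y\in R_i$. Letting $x\to y$ in
$G(f^{j_i}(x),\omega_i)=\sum_{y'\in R_i}G(x,y')$, we get
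$\sum_{y'\in R_i\setminus\{y\}}G(y,y')=-\ell(y)$. For $i<l$, we have
\begin{gather*}
 \sum_{y'\in R_l}\sum_{y\in R_i}G(y',y)=\sum_{y'\in R_l}G(f^{j_i}(y'),\omega_i)
 \le2rd^{j_l}.
\end{gather*}
For a given $l$, there are at most $(d-1)(J-j_l+1)$ indices $i<l$. Therefore
\begin{gather}
 \cE(R)\le-\Lambda+4r(d-1)^2\sum_{j=0}^J(J-j+1)d^j\le-\Lambda+4d^2rD,
 \label{eq:reference}
\end{gather}
where $\cE(R)$ is defined in the same way as $\cE(A)$.

{\bfseries (iii)} We claim that
\begin{gather}
 G(a,y)\le\ell(y)+6r\quad\text{for every }a\in A\text{ and }y\in R.
 \label{eq:depth}
\end{gather}
Let $y\in R_i$. The derivation $\partial=\partial/\partial\omega_i$ of $\Omega$
acts coefficientwise on $\bL(\Omega)$. It vanishes on $\bL(\bC)$ and satisfies
$|\partial x|\le|x|$. Using the coordinate $1/z$ in the source if necessary, we
may assume $|y|\le1$. Differentiating $f^{j_i}(y)=\omega_i$ gives
$|\partial y|=1/(f^{j_i})^\#(y)$. If $|a|\le1$, then
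$[a,y]=|y-a|\ge|\partial(y-a)|=|\partial y|$. Otherwise $[a,y]=1\ge|\partial y|$.
So $-\log[a,y]\le\log(f^{j_i})^\#(y)$, and \eqref{eq:depth} follows from
$|g|\le r$.

{\bfseries (iv)} Choose lifts $\tilde a,\tilde y$ of norm $1$. Cauchy's
determinant formula reads
\begin{gather*}
 \Bigl|\det\Bigl(\frac1{\tilde a\wedge\tilde y}\Bigr)_{a\in A,\,y\in R}\Bigr|
 =\frac{\prod_{\{a,a'\}}[a,a']\cdot\prod_{\{y,y'\}}[y,y']}{\prod_{a,y}[a,y]},
\end{gather*}
where the products in the numerator are over unordered pairs of distinct points.
The left side is at most the largest absolute value of a term in the expansion of
the determinant. Take logarithms and add $\sum_{x\in A\cup R}g(x)$ to both sides.
With $G(A,R):=\sum_{a,y}G(a,y)$, we obtain from \eqref{eq:depth}
\begin{gather*}
 -\tfrac12\cE(A)-\tfrac12\cE(R)+G(A,R)\le\Lambda+6rD.
\end{gather*}
Together with \eqref{eq:reference} and \eqref{eq:Lambda}, this yields
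\begin{gather}
 -\cE(A)\le L\sum_ij_id^{j_i}+(4d^2+16)rD-2G(A,R).\label{eq:local}
\end{gather}
By \eqref{eq:pullback} and \eqref{eq:generic},
$G(A,R)=\sum_i\sum_{a\in A}G^T(f^{j_i}(a),\omega_i)$. Each $f^{j_i}(A)$ is again a
set of $D$ periodic points, and $m\le C\log(2D)$. So Lemma \ref{th:discrepancy}
gives $\int_S|G(A,R)|\le C\sqrt D\log^2(2D)$. Now sum \eqref{eq:local} over $S$,
and use \eqref{eq:energy}, \eqref{eq:lyapunov}, and
$\sum_ij_id^{j_i}\le D\log_dD$.
\end{proof}

\subsection{Collisions with points of lower period}
For $a\in P_n$ and $w$ over $V$, let $I_w(a)$ be the sum of $G_w(a,b)$ over the
fixed points $b\notin P_n$ of $f^n$, counted with multiplicity.

\begin{lemma}\label{th:lower}
For every large enough $n$,
\begin{gather*}
 \int_VI(a)\le C\log n\quad\text{for every }a\in P_n,\qquad\text{and}\qquad
 \sum_{a\in P_n}\int_VI(a)\le Cn\,d^{n/2}.
\end{gather*}
\end{lemma}

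\begin{proof}
Choose $n_1$ such that $f^{n_1}$ fixes, with multiplier $1$, all the periodic
points of $f$ whose multipliers are roots of unity. Suppose that $a\in P_n$
collides with one of these points over $t\in V$, and let $x$ be their common
reduction. Then $x$ has the same multiplicity as a fixed point of $f_t^{n_1}$ and
of $f_t^{nn_1}$. So every fixed point of $f^{nn_1}$ reducing to $x$ is fixed by
$f^{n_1}$, and $n\mid n_1$. Hence for $n>n_1$, only simple fixed points $b$ of
$f^n$ contribute to $I_w(a)$.

By the first formula in \eqref{eq:multiplier},
$I_w(a)\le\sum_pG_w(f^{n/p}(a),a)$, where $p$ ranges over the prime divisors of
$n$. By \eqref{eq:product},
$\int_VG(f^{n/p}(a),a)=-\int_SG(f^{n/p}(a),a)\le2H$. This gives the first bound.

For a simple fixed point $b\notin P_n$ of $f^n$, the second formula in
\eqref{eq:multiplier} and \eqref{eq:lipschitz} give
\begin{gather*}
 \int_V\sum_{a\in P_n}G(a,b)\le-\int_V\log|(f^n)'(b)-1|
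 =\int_S\log|(f^n)'(b)-1|\le2Hn.
\end{gather*}
There are at most $Cd^{n/2}$ such $b$, which gives the second bound.
\end{proof}

\subsection{Proof of Theorem \ref{th:iso}}
Let $A\subset P_n$ and $D:=\#A\ge1$. By \eqref{eq:height} and
\eqref{eq:multiplier},
\begin{gather}
 \sum_{a\in A}\hgt(\lambda_a)
 =\int_V\cE(A)+A\cdot(P_n\setminus A)+\sum_{a\in A}\int_VI(a).\label{eq:balance}
\end{gather}
Set $C_1=C_1(d):=4+(4d^2+16)C_0(d)$. Choose $C_f$ such that
$\#\Sigma_n\le C_f\,n/10$, and suppose that $D\ge C_f\,n$. We apply Propositions
\ref{th:heights} and \ref{th:discriminant} and Lemma \ref{th:lower} to
\eqref{eq:balance}.

If $D\le n^6$, then the left side of \eqref{eq:balance} is at least
$\frac9{20}Dnh$. Hence
\begin{gather*}
 A\cdot(P_n\setminus A)\ge D\bigl(\tfrac9{20}nh-C\log n\bigr)\ge\tfrac13Dnh.
\end{gather*}
If $D>n^6$, then the left side of \eqref{eq:balance} is at least
$(D-n^4)(n-1)h\ge D(n-2)h$. When $n^6<D\le d^{2n/3}$, we have $n-\log_dD\ge n/3$,
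so that
\begin{gather*}
 A\cdot(P_n\setminus A)\ge Dh(n-\log_dD-C\log n)\ge\tfrac13Dh(n-\log_dD).
\end{gather*}
When $D>d^{2n/3}$, the error terms $C\sqrt D\log^2(2D)$ and $Cn\,d^{n/2}$ are each
at most $Dh$, so that
\begin{gather*}
 A\cdot(P_n\setminus A)\ge Dh(n-\log_dD-C_1).
\end{gather*}
The left side is non-negative, so this remains true after dividing the right side
by $3$. \qed

\subsection{Proof of Theorem \ref{th:connected}}
Set $C(d):=d^{C_1+1}$.

\begin{lemma}\label{th:dichotomy}
Let $n$ be large, and let $A\subset P_n$ be a non-empty $f$-invariant set such
that $A\cdot(P_n\setminus A)=0$. Then either $\#A\ge d^{n-C_1}$ or
$A\subset\Sigma_n$.
\end{lemma}

\begin{proof}
If $\#A\ge C_f\,n$, we apply Theorem \ref{th:iso}. Otherwise \eqref{eq:balance},
Proposition \ref{th:discriminant}, and Lemma \ref{th:lower} give
$\sum_{a\in A}\hgt(\lambda_a)\le Cn\log n$. The $n$ points of a cycle have the
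same multiplier, so $\hgt(\lambda_a)\le C\log n\le nh/2$ for every $a\in A$.
\end{proof}

Let $A\subset P_n$ be the generic fiber of a connected component of $X_n$. It is
Galois stable, and $A\cdot(P_n\setminus A)=0$. The map $f$ is an automorphism of
$X_n$, so it permutes the connected components, and Lemma \ref{th:dichotomy}
applies to $\bigcup_jf^j(A)$. If this union is contained in $\Sigma_n$, then by
Proposition \ref{th:heights} the component is one of at most $C$ components of
total degree at most $Cn$. Otherwise $\#A\ge d^{n-C_1}/n\ge C_f\,n$, and Theorem
\ref{th:iso} gives $\#A\ge d^{n-C_1}$. \qed

\section{Proof of Theorem \ref{th:galois}}\label{sec:galois}

A finite extension of $K$ only shrinks the Galois group, so we may make one
whenever convenient.

\subsection{Collisions in a one-dimensional slice}
Let $f$ be a slice with $\dim V=1$, and write $\delta=\delta(f)$ and
$\kappa=\kappa(f)$. Then $1\le\delta\le\kappa+1$. In each of the $\delta$ grand
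orbits, choose a point lying in the strict forward orbit of all the critical
points in that grand orbit. Let $Z$ be the finite set which consists of
\begin{itemize}
\item the orbit of each non-preperiodic critical point, up to but not including
the chosen point,
\item the orbits of the preperiodic critical points, and
\item the $\kappa$ cycles counted by $\kappa(f)$.
\end{itemize}
Choosing the $\delta$ points far enough along the orbits, we have $\#Z\ge3$. The
set $Z$ contains all the critical points, and $Z^+:=Z\cup f(Z)$ has $\#Z+\delta$
elements.

We may assume that $Z^+\subset\bP^1(K)$. We shrink $V$ so that the points of
$Z^+$ have distinct specializations at every $t\in V$, and so that the
differential of $V\to\rM_d$ vanishes nowhere. Then the local degree of $f_t$ at
each point of $Z$ does not depend on $t\in V$.

\begin{proposition}\label{th:inertia}
Let $n>\#Z$ be large, and suppose that two distinct points $a,b\in P_n$ collide
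at a place $w$ over $V$. Then one of the following holds.
\begin{enumerate}
\item[(a)] All the points of $P_n$ which collide with $a$ at $w$ belong to the
cycle of $a$, and $\sum_{b'\in P_n\setminus\{a\}}G_w(a,b')\le n\,I_w(a)$.
\item[(b)] The points $a$ and $b$ belong to different cycles, and some element of
$\Gal(\oK/K)$ exchanges $a$ and $b$ and fixes all the other cycles in $P_n$.
\end{enumerate}
\end{proposition}

The transversality argument in the proof follows the method of Thurston and
Epstein, which Buff and Tan \cite{BT} applied to the quadratic dynatomic curves.

\begin{proof}
Let $w$ lie over $t_0\in V$, set $\phi:=f_{t_0}$, and let $x$ be the common
reduction of $a$ and $b$. It is a multiple fixed point of $\phi^n$. Let $m,q,\nu$
be as in Subsection \ref{sec:epstein}, so that $mq\mid n$. We have
$\kappa(\phi)\ge\kappa$ and $\delta(\phi)\le\delta\le\kappa+1$. So by (E1), the
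cycle $\Gamma$ of $x$ is the only parabolic cycle of $\phi$, and
\begin{gather}
 \nu=1\quad\text{and}\quad\delta(\phi)=\delta=\kappa+1.\label{eq:saturated}
\end{gather}
Each of $f^{mq}$ and $f^n$ has exactly $q+1$ fixed points reducing to $x$, counted
with multiplicity. So these points are the same, and $n=mq$.

Suppose that $q>1$. One of these $q+1$ points, say $b_0$, is fixed by $f^m$, and
the others are $f^{mi}(a)$ for $0\le i<q$. On the residue disk of $b_0$, the map
$f^{mi}$ is a power series with integral coefficients. For $0<i<q$, its
derivative at $b_0$ does not reduce to $1$, so $[f^{mi}(a),a]_w=[a,b_0]_w$. The
sum in (a) is therefore $(q-1)G_w(a,b_0)$, and (a) holds.

Suppose that $q=1$. Then $x$ has exact period $n$, so $a$ and $b$ belong to
different cycles. The points of all the other cycles in $P_n$ reduce to simple
fixed points of $\phi^n$, so the inertia group at $w$ fixes them. Let $t$ be a
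local parameter at $t_0$. It is enough to show that
\begin{gather}
 \partial_tf_t^n(x)|_{t=t_0}\ne0.\label{eq:transversal}
\end{gather}
Indeed, the curve $f_t^n(z)=z$ is then smooth at $(t_0,x)$ and simply ramified
over $V$, so that the inertia group exchanges $a$ and $b$.

{\bfseries (i)} Write $Z_0$ and $Z_0^+$ for the specializations of $Z$ and $Z^+$
at $t_0$. By \eqref{eq:saturated}, no non-preperiodic critical point of $f$
becomes preperiodic at $t_0$. So every periodic point in $Z_0^+$ has period at
most $\#Z$, and $\Gamma\cap Z_0^+=\emptyset$. Set $Y:=Z_0\cup\Gamma$ and
$Y^+:=Z_0^+\cup\Gamma$, and choose a coordinate in which $Y^+\subset\bC$.

Let $\cQ$ be the space of quadratic differentials as in (E2) whose poles lie in
$Y$. Let $\cQ^+$ be the space of those with at most simple poles, all lying in
$Y^+$. Then
\begin{gather*}
 \dim\cQ=\#Y-3+\kappa\quad\text{and}\quad\dim\cQ^+=\#Y+\delta-3=\dim\cQ+1.
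\end{gather*}
The set $Y^+$ contains $\phi(Y)$, and hence the critical values of $\phi$. Since
$\phi$ has a parabolic cycle, it is not a Latt\`es map. So by (E2), $\nabla\cQ$ is
a hyperplane in $\cQ^+$. A function $u:Y^+\to\bC$ defines a linear form on
$\cQ^+$ by
\begin{gather*}
 \langle u,\psi(z)dz^2\rangle:=\sum_{y\in Y^+}u(y)\res_y\psi(z)dz.
\end{gather*}
By the residue theorem and a dimension count, this form is zero if and only if
$u$ is the restriction of a holomorphic vector field on $\bP^1$.

{\bfseries (ii)} Assume that \eqref{eq:transversal} fails, and set
$\xi:=\partial_tf_t|_{t=t_0}$. Define $u$ on $Z_0^+$ as the velocity at $t_0$ of
the corresponding point of $Z^+$. Define it on $\Gamma$ by $u(x)=0$ and
\begin{gather}
 u(\phi(y))=\phi'(y)u(y)+\xi(y).\label{eq:velocity}
\end{gather}
This recursion closes up along $\Gamma$ exactly because \eqref{eq:transversal}
fails. We claim that $\langle u,\cdot\rangle$ vanishes on $\nabla\cQ$.

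Regard $u$ as a locally constant vector field near $Y^+$. The vector field
$\eta:=(\xi/\phi')\partial_z$ is meromorphic on $\bP^1$, with poles only at
critical points. Near $Y$, set $\theta:=\phi^*u-u-\eta$. By \eqref{eq:velocity},
$\theta$ vanishes on $\Gamma$. For a point $y(t)$ of $Z$ of local degree $e$, write
\begin{gather*}
 f_t(y(t)+\zeta)-f_t(y(t))=\gamma_y(t)\zeta^e+O(\zeta^{e+1}),
 \quad\gamma_y(t_0)\ne0.
\end{gather*}
Differentiating this in $t$, we get
\begin{gather}
 \theta=\Bigl(-\frac{\gamma_y'(t_0)}{e\,\gamma_y(t_0)}\,\zeta+O(\zeta^2)\Bigr)
 \partial_\zeta\quad\text{near }y(t_0).\label{eq:theta}
\end{gather}
Let $\psi\in\cQ$. The $1$-form $\psi\theta$ has no residue at a point of $Y$ where
$\psi$ has at most a simple pole. Along each of the $\kappa$ cycles, its residues
add up to $-\beta\sum_y\gamma_y'(t_0)/\gamma_y(t_0)$. This is $0$, because the
multiplier $\prod_y\gamma_y(t)$ is constant. Next,
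$\sum_Y\res(\psi\eta)=0$ by the residue theorem. Finally,
\begin{gather*}
 \sum_Y\res(\psi\cdot\phi^*u)=\sum_{Y^+}\res(\phi_*\psi\cdot u),
\end{gather*}
since the points of $\phi^{-1}(Y^+)\setminus Y$ are neither critical points nor
poles of $\psi$. These three identities give $\langle u,\nabla\psi\rangle=0$, as
claimed.

{\bfseries (iii)} Define $u_1:=0$ on $Z_0^+$ and $u_1(\phi^j(x)):=(\phi^j)'(x)$ on
$\Gamma$. This is well defined since $(\phi^n)'(x)=1$. The computation in (ii),
with $\xi=0$, shows that $\langle u_1,\cdot\rangle$ also vanishes on $\nabla\cQ$.
This form is not zero, since a holomorphic vector field which vanishes on $Z_0$
is zero. Hence for some $s\in\bC$, the function $u-su_1$ is the restriction of a
holomorphic vector field $\chi$. In particular $\chi=u$ on $Z_0^+$.

The meromorphic vector field $\phi^*\chi-\chi-\eta$ is holomorphic outside $Z_0$.
Near $Z_0$ it equals $\theta+\phi^*(\chi-u)-(\chi-u)$, and each of these three
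terms vanishes on $Z_0$. Since $\#Z_0\ge3$, the field is zero. That is,
$\xi=\chi\circ\phi-\phi'\chi$ is tangent to the conjugacy class of $\phi$. So the
differential of $V\to\rM_d$ vanishes at $t_0$, which is a contradiction.
\end{proof}

\subsection{The case $\dim V=1$}
Let $n$ be large. Join two cycles in $P_n$ by an edge if a point of one collides
with a point of the other at some place over $V$. By Proposition
\ref{th:inertia}, the transposition of any two joined cycles is induced by an
element of $\Gal(\oK/K)$. So the Galois image contains $\prod_O\Sym(O)$, where $O$
ranges over the connected components of this graph.

Lemma \ref{th:dichotomy} applies to the union of the cycles in each $O$. Let
$E_n$ be the union of those components which are contained in $\Sigma_n$. By
Proposition \ref{th:heights}, $E_n$ consists of boundedly many cycles and
satisfies (i). Every other component contains at least $d^{n-C_1}$ points, which
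gives (iii).

Let $A$ be the Galois orbit of a point of $P_n\setminus E_n$. It meets every cycle
of the component containing that point, so $\#A\ge d^{n-C_1}/n$. A collision
between $A$ and $P_n\setminus A$ cannot be of type (b). So by Proposition
\ref{th:inertia} and Lemma \ref{th:lower},
\begin{gather*}
 A\cdot(P_n\setminus A)\le n\sum_{a\in P_n}\int_VI(a)\le Cn^2d^{n/2}
 \le\frac h3\cdot\#A.
\end{gather*}
Theorem \ref{th:iso} now gives $\log_d(d^n/\#A)\le C_1+1$, which is (ii).

\subsection{The general case}
We argue by induction on $\dim V$. Let $\dim V\ge2$. Passing to a finite cover of
an open subset, we may assume that $V\to\rM_d$ is quasi-finite, that the critical
points are sections over $V$, and that the points of the $\kappa(f)$ cycles are
pairwise disjoint sections. We may also assume that no $f_t$ is a flexible
Latt\`es map, since these maps form a subvariety of $\rM_d$ of dimension at most
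one.

By Thurston's rigidity theorem, some critical point $c$ is not preperiodic. Choose
an algebraic curve in $V$ on which $c$ is not persistently preperiodic. The family
is not isotrivial on this curve. So by Dujardin--Favre \cite[Theorem 2.5]{DF}, the
maps $t\mapsto f_t^j(c(t))$, $j\in\bN$, do not form a normal family on it, and by
Montel's theorem $c(t)$ is preperiodic for some $t$. Hence for some $i>j$, the
equation $f_t^i(c(t))=f_t^j(c(t))$ defines a non-empty hypersurface in $V$. Let
$V'$ be the smooth locus of one of its irreducible components. On restricting $f$
to $V'$, the number $\delta$ drops by at least one and $\kappa$ does not drop. So
the restriction is a slice of dimension $\dim V-1$.

Let $U\subset V$ be the open set over which $\Phi_n$ has simple roots. For large
$n$, it meets $V'$. The Galois group of $\Phi_n$ over $\bC(V)$ is the monodromy
group of the covering of $U$ formed by these roots. It contains the monodromy
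group over $U\cap V'$, and the two act on the same fiber, commuting with the
dynamics. So (i), (ii), and (iii) for $V'$ imply the same assertions for $V$. This
completes the proof of Theorem \ref{th:galois}. \qed

\begin{remark}\label{th:polynomial}
If $f$ is a slice of polynomials with $\delta(f)\le\dim V$, we can take
$E_n=\emptyset$, so $\Phi_n$ has at most $C(d)$ irreducible factors for large $n$.
Indeed, the induction reduces us to $\dim V=\delta(f)=1$, and we may take $f$
monic and centered. In \eqref{eq:defect}, a preperiodic $c$ contributes at most
$0$ by \eqref{eq:product}. So \eqref{eq:deep} holds with $\sigma(A)$ defined using
only the non-preperiodic $c$. At a place over $S$ where $f$ has integral
coefficients, Lemma \ref{th:fatou} and \eqref{eq:derivative} give $[a,c]_w=1$. At
any other place some critical orbit tends to $\infty$, as the residue
characteristic is $0$. Since $\delta(f)=1$, every non-preperiodic $c$ then lies in
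the basin of $\infty$, at a positive distance from $\bigcup_{n>1}P_n$. So
$\sigma(A)\le C$, and $\Sigma_n=\emptyset$ for large $n$.
\end{remark}

\section{A few examples}\label{sec:examples}

\subsection{A slice with reducible dynatomic polynomials}\label{sec:reducible}
Let $f_t(z)=z(z-t)^{d-1}$. All its critical points other than $t/d$ are
preperiodic, and the multiplier $(-t)^{d-1}$ of the fixed point $0$ is not
constant. So $f$ is a slice. We have
\begin{gather*}
 \frac{f^n(z)-z}{z}=\prod_{\zeta^{d-1}=1}
 \Bigl(\prod_{j=0}^{n-1}\bigl(f^j(z)-t\bigr)-\zeta\Bigr).
\end{gather*}
The left side has simple roots, as is seen at $t=0$. Each factor on the right has
degree $(d^n-1)/(d-1)$, so for large $n$ it has a root in $P_n$. Hence $\Phi_n$
has at least $d-1$ irreducible factors, and $C(d)$ must grow with $d$.

\subsection{A symmetric family}\label{sec:symmetric}
Let $f_t(z)=z^3+tz$, and let $n$ be even (cf.\ \cite{Manes}). The $3^{n/2}-1$
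non-zero solutions of $f^{n/2}(z)=-z$ form a Galois stable set, and all but
$O(3^{n/3})$ of them lie in $P_n$. So the assertion (ii) of Theorem
\ref{th:galois} fails for this family, which has $\delta(f)=2$ and $\kappa(f)=0$.
Theorem \ref{th:connected} still applies, and shows that for large $n$ the closure
of these points meets the rest of $X_n$.

\subsection{Latt\`es families}
Let $f$ be induced by multiplication by $m\ge2$ on a non-isotrivial family of
elliptic curves. Let $n>1$ be odd, and let $p$ be a primitive prime divisor of
$m^n-1$. For every $N$ with $p\mid N\mid m^n-1$, the torsion points of exact order
$N$ project to points of exact period $n$. Different values of $N$ give disjoint
curves over the locus of smooth fibers, and the number of such $N$ is unbounded as
$n$ varies. So Latt\`es families have to be excluded from Theorems \ref{th:galois}
and \ref{th:connected}.

\begin{thebibliography}{99}

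\bibitem{Baker06}
M.~Baker, \emph{A lower bound for average values of dynamical Green's functions},
Math. Res. Lett. \textbf{13} (2006), 245--257.

\bibitem{Baker09}
M.~Baker, \emph{A finiteness theorem for canonical heights attached to rational
maps over function fields}, J. Reine Angew. Math. \textbf{626} (2009), 205--233.

\bibitem{BR10}
M.~Baker and R.~Rumely, \emph{Potential theory and dynamics on the Berkovich
projective line}, Math. Surveys Monogr. \textbf{159}, Amer. Math. Soc., 2010.

\bibitem{Trends}
R.~Benedetto, P.~Ingram, R.~Jones, M.~Manes, J.~H. Silverman, and T.~J. Tucker,
\emph{Current trends and open problems in arithmetic dynamics}, Bull. Amer. Math.
Soc. \textbf{56} (2019), 611--685.

\bibitem{Bousch}
T.~Bousch, \emph{Sur quelques probl\`emes de dynamique holomorphe}, Th\`ese,
Universit\'e de Paris-Sud, 1992.

\bibitem{BT}
X.~Buff and Tan Lei, \emph{The quadratic dynatomic curves are smooth and
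irreducible}, in Frontiers in complex dynamics, Princeton Univ. Press, 2014,
49--72.

\bibitem{CS}
G.~S. Call and J.~H. Silverman, \emph{Canonical heights on varieties with
morphisms}, Compositio Math. \textbf{89} (1993), 163--205.

\bibitem{DeMarco03}
L.~DeMarco, \emph{Dynamics of rational maps: Lyapunov exponents, bifurcations, and
capacity}, Math. Ann. \textbf{326} (2003), 43--73.

\bibitem{DH93}
A.~Douady and J.~H. Hubbard, \emph{A proof of Thurston's topological
characterization of rational functions}, Acta Math. \textbf{171} (1993), 263--297.

\bibitem{DP}
J.~R. Doyle and B.~Poonen, \emph{Gonality of dynatomic curves and strong uniform
boundedness of preperiodic points}, Compos. Math. \textbf{156} (2020), 733--743.

\bibitem{DF}
R.~Dujardin and C.~Favre, \emph{Distribution of rational maps with a preperiodic
critical point}, Amer. J. Math. \textbf{130} (2008), 979--1032.

\bibitem{Epstein}
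A.~L. Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura
inequality}, Stony Brook IMS Preprint 1999/1, arXiv:math/9902158.

\bibitem{Fakhruddin}
N.~Fakhruddin, \emph{The algebraic dynamics of generic endomorphisms of $\bP^n$},
Algebra Number Theory \textbf{8} (2014), 587--608.

\bibitem{FR06}
C.~Favre and J.~Rivera-Letelier, \emph{\'Equidistribution quantitative des points
de petite hauteur sur la droite projective}, Math. Ann. \textbf{335} (2006),
311--361.

\bibitem{GO}
Y.~Gao and Y.~F. Ou, \emph{The dynatomic periodic curves for polynomial
$z\mapsto z^d+c$ are smooth and irreducible}, arXiv:1304.4751.

\bibitem{GOV}
T.~Gauthier, Y.~Okuyama, and G.~Vigny, \emph{Approximation of non-archimedean
Lyapunov exponents and applications over global fields}, Trans. Amer. Math. Soc.
\textbf{373} (2020), 8963--9011.

\bibitem{Harper}
L.~H. Harper, \emph{Optimal assignments of numbers to vertices}, J. Soc. Indust.
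Appl. Math. \textbf{12} (1964), 131--135.

\bibitem{Igusa}
J.~Igusa, \emph{Fibre systems of Jacobian varieties III}, Amer. J. Math.
\textbf{81} (1959), 453--476.

\bibitem{Ingram}
P.~Ingram, \emph{The critical height is a moduli height}, Duke Math. J.
\textbf{167} (2018), 1311--1346.

\bibitem{JX}
Z.~Ji and J.~Xie, \emph{Genus and gonality of small curves, dynamical uniform
boundedness, and bifurcation}, arXiv:2607.12561.

\bibitem{KL}
D.~Krumm and A.~Lacy, \emph{Dynatomic Galois groups for a family of quadratic
rational maps}, arXiv:2303.05632.

\bibitem{LS}
E.~Lau and D.~Schleicher, \emph{Internal addresses in the Mandelbrot set and
irreducibility of polynomials}, Stony Brook IMS Preprint 1994/19.

\bibitem{Manes}
M.~Manes, \emph{Moduli spaces for families of rational maps on $\bP^1$}, J. Number
Theory \textbf{129} (2009), 1623--1663.

\bibitem{Milnor93}
J.~Milnor, \emph{Geometry and dynamics of quadratic rational maps}, Experiment.
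Math. \textbf{2} (1993), 37--83.

\bibitem{Milnor3rd}
J.~Milnor, \emph{Dynamics in one complex variable}, third ed., Ann. of Math. Stud.
\textbf{160}, Princeton Univ. Press, 2006.

\bibitem{Morton96}
P.~Morton, \emph{On certain algebraic curves related to polynomial maps},
Compositio Math. \textbf{103} (1996), 319--350.

\bibitem{Morton98}
P.~Morton, \emph{Galois groups of periodic points}, J. Algebra \textbf{201}
(1998), 401--428.

\bibitem{MV}
P.~Morton and F.~Vivaldi, \emph{Bifurcations and discriminants for polynomial
maps}, Nonlinearity \textbf{8} (1995), 571--584.

\bibitem{Okuyama}
Y.~Okuyama, \emph{Parabolic bifurcation loci in the spaces of rational functions},
Nonlinearity \textbf{35} (2022); arXiv:2401.02005.

\bibitem{Silverman}
J.~H. Silverman, \emph{The arithmetic of dynamical systems}, Grad. Texts in Math.
\textbf{241}, Springer, 2007.

\end{thebibliography}

\end{document}
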